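\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{ques}{Question}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\def\cV{\mathcal V}\def\cU{\mathcal U}\def\cW{\mathcal W}
\def\La{\Lambda}\def\eps{\varepsilon}\def\ee{\mathbf e}
\DeclareMathOperator{\Orb}{Orb}\DeclareMathOperator{\Diff}{Diff}

\title{Star systems and homoclinic bifurcations:\\ the $C^1$ density conjecture of Palis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A diffeomorphism is star if no small $C^1$ perturbation of it has a non-hyperbolic periodic orbit. This is known to be equivalent to uniform hyperbolicity. Palis conjectured that every diffeomorphism can be approximated by such systems, or by systems with a homoclinic tangency or a heterodimensional cycle. In the $C^1$ topology, Pujals and Sambarino proved this on surfaces, and Crovisier and Pujals proved a version for attractors in any dimension.

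We prove the $C^1$ conjecture on every closed manifold. Starting from the partial hyperbolicity obtained by Crovisier, we exclude the two remaining kinds of chain recurrence classes: homoclinic classes with one or two weak central directions, and aperiodic classes.
\end{abstract}

\section{Introduction}

\subsection{General setting and history of the problem}

A central aim of $C^1$ dynamics is to match each robust property with a structure on the tangent bundle. The model case is the \emph{star} property, which asks that all periodic orbits of all nearby systems be hyperbolic. It played a key role in the proof of the stability conjecture \cite{M} and is now well understood.
\begin{enumerate}
\item A diffeomorphism is star if and only if it is hyperbolic \cite{Ao,H1}. The same holds for vector fields without zeros \cite{GW}.
\item For vector fields with zeros, Bonatti and da Luz \cite{BdL} introduced multisingular hyperbolicity. They showed that it implies the star property and holds on an open and dense set of star flows.
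\end{enumerate}

Star systems are not dense, so one has to ask what lies outside their closure. Two mechanisms are known to produce robust non-hyperbolicity. A \emph{homoclinic tangency} is a non-transverse intersection between the stable and unstable manifolds of a hyperbolic periodic orbit. A \emph{heterodimensional cycle} consists of two hyperbolic periodic orbits of different stable dimensions, the unstable manifold of each meeting the stable manifold of the other. Palis \cite{Pa} conjectured that there is no third mechanism:

\medskip
\emph{hyperbolic systems, tangencies and cycles together form a dense set.}
\medskip

The main steps towards the $C^1$ conjecture have been the following.
\begin{itemize}
\item Pujals and Sambarino \cite{PS1} proved it on surfaces. Versions for three-dimensional flows are in \cite{AH,CY}.
\item The weak form, which opposes Morse--Smale systems to horseshoes, was proved in \cite{BGW,C2}.
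\item After Wen \cite{W2}, Crovisier \cite{C3} proved that generic diffeomorphisms far from the two bifurcations are partially hyperbolic, with at most two central directions.
\item After Pujals \cite{Pu}, Crovisier and Pujals \cite{CP} proved that these diffeomorphisms have finitely many hyperbolic attractors, whose basins are dense.
\end{itemize}

\subsection{Discussion of the classes of saddle type}

The work \cite{CP} is the closest to ours, and we keep its general plan. If no two points of a homoclinic class lie on the same strong stable manifold, the class is contained in a submanifold and known results apply. Otherwise the class has a \emph{strong connection}. One then tries to turn it into an intersection between the strong manifolds of a periodic orbit, which produces a cycle.

For an attractor, \cite{CP} uses the fact that the class contains its unstable manifolds. For a class of saddle type there is no such help. The two connected points may have recurrent pasts, and their common future may be recurrent too. A perturbation made to move one point then moves the other, and when the central directions are weak these effects do not decay. Hayashi's connecting lemma \cite{H2} controls one orbit crossing a perturbation box, but not two. We overcome this by choosing the orbits through extremal problems and by perturbing in the gaps of the class.

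\section{Presentation of the results}

\subsection{The density theorem}

Let $M$ be a closed manifold of any dimension. A diffeomorphism is \emph{hyperbolic} if its chain recurrent set is hyperbolic, that is, if it satisfies Axiom A and has no cycle.

\begin{theo}\label{t.main}
Every $f\in\Diff^1(M)$ can be $C^1$-approximated by a diffeomorphism which is hyperbolic, or has a homoclinic tangency, or has a heterodimensional cycle.
\end{theo}

Let $\cV$ be the open set of diffeomorphisms that cannot be approximated by tangencies or cycles. The theorem says that star diffeomorphisms are dense in $\cV$.

\begin{coro}\label{c.flow}
A $C^1$ vector field with a global cross-section can be $C^1$-approximated by a star flow, or by a flow with a homoclinic tangency or a heterodimensional cycle.
\end{coro}

\subsection{Homoclinic classes}

For generic $f\in\cV$, a homoclinic class has a splitting $E^{cs}\oplus E^{cu}$. If $E^{cs}$ is not uniformly contracted, then $E^{cs}=E^s\oplus E^c$ with $E^s$ uniformly contracted and $\dim E^c=1$ (see Theorem~\ref{t.crovisier}). We write $W^{ss}$ for the manifolds tangent to $E^s$.

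\begin{theo}\label{t.homoclinic}
Let $f$ be generic in $\cV$ and let $H$ be a homoclinic class on which $E^{cs}$ is not uniformly contracted. Then $W^{ss}(x)\cap H=\{x\}$ for every $x\in H$.
\end{theo}

No uniform expansion of $E^{cu}$ is assumed. The proof studies approximate strong connections between a homoclinic point $a$ and a point $y\in H$.
\begin{itemize}
\item Section~\ref{s.lengths} shows that $a$ needs a long orbit, and that its future can be made no longer than the pasts, up to a constant factor. The second fact handles a weak direction in $E^{cu}$.
\item In Section~\ref{s.gaps} we choose the pair optimally, so that $y$ lies on the edge of a gap of $H$. A perturbation supported in the gaps brings $W^{ss}(a)$ exponentially close to the past of $y$. Either the connecting lemma then applies, or the pair was not optimal.
\end{itemize}
Spreading a push along many iterates is Pugh's idea \cite{Pug}, and shortening orbits is Hayashi's. Boundary points of partially hyperbolic classes were used in \cite{CP}.

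\subsection{Aperiodic classes}

\begin{theo}\label{t.aperiodic}
For generic $f\in\cV$, every chain recurrence class contains a periodic orbit.
\end{theo}

This is proved in Section~\ref{s.aperiodic}. Our arguments do not treat the $C^r$ topology for $r>1$, nor general flows.

\begin{ques}
Can every vector field be $C^1$-approximated by one which is multisingular hyperbolic, or has a homoclinic tangency, or has a heterodimensional cycle?
\end{ques}

\section{Basic definitions and preliminaries}

\subsection{Chain recurrence classes far from homoclinic bifurcations}

A \emph{plaque family} tangent to an invariant bundle $E$ is a continuous family of $C^1$ disks $\cW(x)$ tangent to $E_x$ at $x$. It is \emph{trapped} if $f(\overline{\cW(x)})\subset\cW(f(x))$. The bundle is \emph{thin trapped} if some plaque family contains trapped families of arbitrarily small diameter.

\begin{theo}[{\cite[Main Theorem, Addenda A and B]{C3}, see also \cite[Section 2]{CP}}]\label{t.crovisier}
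For generic $f\in\cV$, the periodic orbits are hyperbolic and each chain recurrence class is of one of two kinds.
\begin{enumerate}
\item A homoclinic class $H(p)$ with a dominated splitting $E^{cs}\oplus E^{cu}$, where $\dim E^{cs}$ is the stable dimension of $p$. The two bundles are thin trapped by $f$ and $f^{-1}$ respectively. If $E^{cs}$ is not uniformly contracted, it has a dominated splitting $E^s\oplus E^c$ with $E^s$ uniformly contracted and $\dim E^c=1$, and there are periodic orbits homoclinically related to $p$ whose exponent along $E^c$ is arbitrarily close to $0$. The symmetric statement holds for $E^{cu}$.
\item A minimal set without periodic points, with a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$ and $\dim E^c=1$. All its central exponents vanish, and $E^s\oplus E^c$ and $E^c\oplus E^u$ are thin trapped by $f$ and $f^{-1}$ respectively.
\end{enumerate}
\end{theo}

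\begin{theo}[\cite{BC2,CP}]\label{t.extremal}
Let $f$ be generic in $\cV$ and let $H$ be a homoclinic class as above, with $E^{cs}=E^s\oplus E^c$. If $W^{ss}(x)\cap H=\{x\}$ for all $x\in H$, then $E^{cs}$ is uniformly contracted.
\end{theo}

Indeed, by \cite{BC2} the class lies in a locally invariant submanifold tangent to $E^c\oplus E^{cu}$. The conclusion is then the theorem on extremal bundles of \cite[Section 2]{CP}, which extends \cite{PS2}, applied to $f^{-1}$.

\begin{proof}[Proof of Theorem~\ref{t.main} from Theorems~\ref{t.homoclinic} and~\ref{t.aperiodic}]
Let $f$ be generic in $\cV$. All its classes are homoclinic classes. Theorems~\ref{t.homoclinic} and~\ref{t.extremal}, for $f$ and for $f^{-1}$, show that they are hyperbolic. By shadowing, a hyperbolic chain recurrence class is isolated. Hence there are finitely many classes and $f$ is hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.flow}]
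We may assume that the field is smooth. Its return map is approximated by diffeomorphisms of one of the three types, and these may be taken smooth. Each is the return map of a $C^1$-close field, obtained by inserting a small isotopy next to the section.
\end{proof}

\subsection{Local estimates}\label{ss.local}

From now on $f$ is generic in $\cV$, and $\La$ is a class with a dominated splitting $E^s\oplus E^c\oplus F$, where $E^s$ is uniformly contracted and $\dim E^c=1$. Put $\alpha(x)=\|Df|_{E^c_x}\|$. By \cite{Go} there are $\lambda<1$ and a continuous metric, making the bundles orthogonal, such that
\begin{equation}\label{e.dom}
\|Df|_{E^s_x}\|\le\lambda\min(1,\alpha(x)),\qquad \|Df^{-1}|_{F_{f(x)}}\|\le\lambda/\alpha(x).
\end{equation}
Let $C_0\ge3$ be larger than the norms of $Df^{\pm1}$. The \emph{central product} of an orbit segment is the product of $\alpha$ along it. We write $\alpha_k(x)$ for the central product of $f^{-k}(x),\dots,f^{-1}(x)$.

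Given $\gamma>0$, we replace the metric and the splitting near $\La$ by smooth $\gamma$-approximations, still orthogonal. For nearby points, $y-x$ denotes the velocity at the midpoint of the geodesic from $x$ to $y$, and $x+v$ means $\exp_xv$. We write $v=v^s+v^c+v^u$ with $v^u\in F$. At distances below some $\rho=\rho(\gamma)$, these vectors add as in Euclidean space, and $f$ acts on them as a block diagonal map satisfying \eqref{e.dom}. Both statements hold with relative errors $O(\gamma)$.

The parameter $\gamma$ is chosen after all other parameters except $\rho$, and the constants in $O(\gamma)$ may depend on these earlier choices. In Sections~\ref{s.lengths} and~\ref{s.gaps}, the letters $C$ and $c$ denote positive constants independent of the scale $s$ defined next. The scale is always taken small last.

Let $x\ne y$ be points of $\La$ at distance $s\le\rho$, and $v=y-x$. The pair has \emph{scale} $s$ and \emph{slope} $(|v^c|+|v^u|)/|v^s|$. It is \emph{steep} if its slope is at most $1$. Under backward iteration of a steep pair, $|v^s|$ grows exponentially and the slope decreases exponentially down to $O(\gamma)$. Hence:

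\begin{itemize}
\item[(S)] If steep pairs of arbitrarily small scale have their first point in a compact invariant set $D$, then $W^{ss}(x)\cap\La\ne\{x\}$ for some $x\in D$.
\end{itemize}
To see this, iterate the pairs backward up to a fixed scale and take a limit. Conversely, large forward iterates of a strong connection are steep pairs.

\subsection{Perturbation lemmas}

Fix $\eps_0>0$ so small that every $g$ which is $6\eps_0$-close to $f$ belongs to $\cV$ and preserves the cone fields of the splitting near $\La$. Points whose forward $g$-orbit stays near $\La$ have local strong stable manifolds of uniform size. These are graphs over $E^s$ of slope $O(\gamma+d_{C^1}(f,g))$. A periodic orbit near $\La$ with small central exponent also has strong unstable manifolds $W^{uu}$, tangent to the cone around $F$.

Compact parts of these manifolds depend continuously on $g$ \emph{for the $C^0$ topology}, as long as $g$ stays $6\eps_0$-close to $f$. Indeed, a $C^0$ limit of the local manifolds is again an invariant family of graphs in the cones.

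The next lemma is due to Pujals \cite{Pu}. We recall the proof because we need it uniformly in $g$.

\begin{lemm}\label{l.cycle}
There is $0<\chi_0<\frac1{10}|\log\lambda|$ with the following property. If $g$ is $4\eps_0$-close to $f$ and $Q$ is a periodic orbit of $g$ near $\La$ with central exponent in $[-\chi_0,\chi_0]$, then $W^{ss}(Q)\cap W^{uu}(Q)=Q$.
\end{lemm}

\begin{proof}
Suppose that $z\notin Q$ lies in the intersection. By Franks' lemma \cite{F}, an $\eps_0$-perturbation makes the central multiplier equal to $\pm1$. A further small perturbation creates two hyperbolic orbits $Q^+$ and $Q^-$ of different stable dimensions, with a central segment going from $Q^+$ to $Q^-$. All this happens in an arbitrarily small neighborhood of $Q$. So $W^{uu}(Q^-)$ and $W^{ss}(Q^+)$ pass arbitrarily close to $z$, and a small perturbation near $z$ makes them meet. This is a heterodimensional cycle in $\cV$, which is impossible.
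\end{proof}

\begin{theo}[Connecting lemma \cite{H2}, uniform version \cite{W1}]\label{t.connecting}
There are $K>1$, $N\ge1$, $r_0>0$ and a neighborhood $\cU_1$ of $f$ with the following property. Let $g\in\cU_1$ and let $B=B(z,Kr)$ be a closed ball with $r<r_0$. Assume that $B,\dots,g^N(B)$ are pairwise disjoint, and call their union $\Delta$ the \emph{tube}. Let $x,x'\notin\Delta$ and $i,j>0$ be such that $g^i(x)$ and $g^{-j}(x')$ belong to $B(z,r)$. Then there is $g'$, $\eps_0$-close to $f$ and equal to $g$ outside $\Delta$, for which $x'$ is a forward iterate of $x$.

When $g=f$, one may require that the $g'$-orbit from $x$ to $x'$ be contained in $\Delta\cup\{x,\dots,f^i(x)\}\cup\{f^{-j}(x'),\dots,x'\}$.
\end{theo}

For the last sentence see the perturbation boxes of \cite[Th\'eor\`eme 2.1]{BC1}, or \cite[Theorem 5]{C1}.

\section{Approximate strong connections and lengths of orbits}\label{s.lengths}

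In this section and the next we assume that Theorem~\ref{t.homoclinic} fails for a class $H$. We take $\La=H$ and $F=E^{cu}$.

\subsection{A weak periodic orbit and the local product structure}

\begin{lemm}\label{l.twosided}
$H$ is the homoclinic class of a periodic orbit $P$ with central exponent in $(-\chi_0,0)$ and with the following property. There is $C_P>1$ such that, for each $p\in P$, each orientation of $E^c_p$ and each small $r$, some $q\in H$ satisfies $(q-p)^c\in[r/C_P,r]$. Moreover the direction of $q-p$ tends to $E^c_p$ as $r\to0$.
\end{lemm}

\begin{proof}
Take a periodic point $q_0$ of the class with central exponent in $(-\chi_0/2,0)$, and a transverse homoclinic point $x\in W^s_{loc}(q_0)$. By Lemma~\ref{l.cycle}, $x\notin W^{ss}(q_0)$. Let $\tau$ be twice the period. Then $x$, $f^\tau(x)$, $f^{2\tau}(x)$ lie, in this order, on three distinct strong stable leaves of $W^s_{loc}(q_0)$.

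In the horseshoe generated by $x$, choose a periodic point $p$ very close to $f^\tau(x)$, with exponent close to that of $q_0$. Its stable manifold crosses $W^u(q_0)$ near $x$ and near $f^{2\tau}(x)$, on both sides of $W^{ss}(p)$. The forward iterates of these two points of $H$ give the points $q$.
\end{proof}

A \emph{homoclinic point} will mean a point of $H\cap W^s(P)\cap W^u(P)$ outside $P$. These points are dense in $H$. Let $n^-(x)$ be the least $n\ge0$ with $f^{-n}(x)\in W^u_{loc}(P)$. Let $n^+(x)$ be the least $n\ge0$ with $f^n(x)\in W^s_{loc}(P)$.

Fix trapped plaque families $\cW^{cs}$ and $\cW^{cu}$ of diameter less than $\rho$. There is $\rho'>0$ such that, for $x,y\in H$ with $d(x,y)\le\rho'$, the point
$$[x,y]=\cW^{cu}(x)\cap\cW^{cs}(y)$$
is well defined and lies within $2d(x,y)$ of $x$ and $y$. By trapping, it follows the past of $x$ and the future of $y$. In particular
$$n^-([x,y])\le n^-(x)+C,\qquad n^+([x,y])\le n^+(y)+C.$$
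So the bracket of two homoclinic points belongs to $H$. By continuity, $[x,y]\in H$ for all close $x,y\in H$.

Thin trapping forbids a positive exponent along $E^{cs}$ and a negative exponent along $F$. Otherwise a central curve in a thin plaque would grow beyond the diameter of the plaques. For $\rho$ small this gives:
\begin{equation}\label{e.subexp}
\alpha_m(x)\le Ce^{O(\gamma)m},\qquad d(f^{-m}x,f^{-m}x')\le Ce^{O(\gamma)m}d(x,x')\ \text{ for }x'\in\cW^{cu}(x).
\end{equation}
Every periodic orbit in $H$ therefore has negative central exponent and the same stable dimension as $P$. It is homoclinically related to $P$, because its local manifolds cross the plaques of nearby homoclinic points.

Fix a finite set of homoclinic points which is $\rho'/2$-dense in $H$, and call it the \emph{net}. Given $x\in H$ and $k\ge0$, choose $q$ in the net close to $f^{-k}(x)$ and put $x'=f^k([q,f^{-k}x])$. We say that $x'$ is $x$ \emph{restarted at time $-k$}. It satisfies
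\begin{equation}\label{e.restart}
n^-(x')\le k+C,\qquad n^+(x')\le n^+(x)+C,\qquad d(x,x')\le e^{O(\gamma)k}\alpha_k(x).
\end{equation}

\subsection{Strong stable manifolds of homoclinic orbits}

\begin{lemm}\label{l.block}
Let $g$ be $3\eps_0$-close to $f$ and equal to $f$ near $P$. Let $D$ be the union of $P$ and of a homoclinic orbit of $P$ for $g$ which stays near $H$.
\begin{enumerate}
\item One has $W^u(P)\cap W^{ss}(D)\subset D$.
\item Assume moreover that $g\in\cU_1$ and $g=f$ near $H$. Let $y\in H$ and $z\in W^{ss}(D)$ satisfy $d(y,z)<r<r_0$. If $B=B(y,Kr)$ and its first $N$ iterates are pairwise disjoint, then $B$ meets $D$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The cone fields show that the homoclinic orbit is transverse. So $D$ is the Hausdorff limit of periodic orbits $Q_n$ in a horseshoe, whose central exponents tend to that of $P$. Suppose that $z\notin D$ lies in the intersection. Both $W^u(Q_n)$ and $W^{ss}(Q_n)$ have points close to $z$. Their past and their future, respectively, avoid a fixed ball around $z$. A small perturbation in this ball joins them, contradicting Lemma~\ref{l.cycle}.

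(2) Otherwise the tube is disjoint from $D$. Take a homoclinic point in $B(y,r)$. Apply Theorem~\ref{t.connecting} to a large backward iterate of it and a large forward iterate of $z$. The resulting diffeomorphism contradicts (1).
\end{proof}

\begin{lemm}\label{l.far}
\begin{enumerate}
\item For each homoclinic point $a$, the steep pairs whose first point is in $\Orb(a)$ have scales bounded away from zero.
\item Given $m$ and $R$, the following holds for every steep pair $(x,y)$ of small enough scale $s$. The sets $f^j(B(x,Rs))$, $|j|\le m$, are pairwise disjoint and do not meet $P$.
\end{enumerate}
\end{lemm}

\begin{proof}
We first show that $W^{ss}(Q)\cap H=Q$ for every periodic orbit $Q\subset H$. Suppose that $y\notin Q$ lies in this intersection. Choose connecting orbits from $P$ to $Q$ and back which do not contain $y$. The homoclinic orbits shadowing this loop avoid a fixed ball around $y$. Their strong stable manifolds pass arbitrarily close to $y$. This contradicts Lemma~\ref{l.block}(2).

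Now let $a$ be homoclinic and $y\in W^{ss}(a)\cap H$. By Lemma~\ref{l.block}(2), $y\in P\cup\Orb(a)$. Since $a\notin W^{ss}(P)$, the orbit of $a$ approaches $P$ along $E^c$. This forces $y=a$. Item (1) now follows from (S).

If (2) fails, there are steep pairs with $s\to0$ lying within $Cs$ of a fixed periodic point $q\in H$, because periodic points are hyperbolic. One of $x-q$ and $y-q$ has a component along $E^s_q$ of size at least $s/4$. After a bounded number of backward iterates it gives a steep pair with first point in the orbit of $q$. This contradicts (S) and the first paragraph.
\end{proof}

\subsection{Steep pairs need long orbits}

\begin{lemm}\label{l.long}
For steep pairs $(a,y)$ of scale $s$ with $a$ homoclinic, the ratio $(n^-(a)+n^+(a))/\log(1/s)$ tends uniformly to $\infty$ as $s\to0$.
\end{lemm}

\begin{proof}
We construct another such pair, of scale at most $Cs$, for which $n^-+n^+$ has dropped by an amount tending to $\infty$ as $s\to0$. This can be repeated at least $c\log(1/s)$ times before the scale exceeds $\sqrt s$, which proves the lemma.

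After a bounded number of backward iterates, the slope is less than $1/(100K)$. Then $W^{ss}(a)$ passes within $s/(20K)$ of $y$. By Lemmas~\ref{l.block}(2) and~\ref{l.far}(2), some iterate $b=f^t(a)$ lies in $B(y,s/20)$, and $|t|\to\infty$ as $s\to0$.

Suppose that $t<0$. Then $n^-(a)\to\infty$. Indeed, if $n^-(a)$ stayed bounded we would have $d(b,P)\le d(a,P)/2$. This gives $d(a,P)\le4s$, contrary to Lemma~\ref{l.far}(2). The pair $([b,a],a)$ is steep, and
$$n^-([b,a])\le\max(0,n^-(a)-|t|)+C,\qquad n^+([b,a])\le n^+(a)+C.$$
If $t>0$, the symmetric argument applies to the pair $([a,b],b)$.
\end{proof}

\subsection{The future can be chosen as short as the pasts}

The next lemma is immediate when $F$ is uniformly expanded. In general it replaces that expansion.

\begin{lemm}\label{l.short}
There is $C_1$, independent of $\gamma$, with the following property. Let $(x_1,x_2)$ be a steep pair of small scale $s$, with $n^-(x_1),n^-(x_2)\le n$. Then some $x\in H$ satisfies
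$$d(x,x_1)\le C_1s,\qquad n^+(x)\le C_1(n+\log(1/s)).$$
\end{lemm}

\begin{proof}
Let $\eta$ be small compared with $\eps_0$. After a bounded number of backward iterates, the slope is at most $\eta$. Put $B=B(x_1,4s)$.

By domination there is $L$ with the following property. If $g$ is $3\eps_0$-close to $f$ and equals $f$ on $B,\dots,f^{L-1}(B)$, and the forward $g$-orbit of $x_1$ stays near $H$, then $W^{ss}_g(x_1)$ has slope at most $\eta$ in $B$. Choose $R_1$ with $f^L(B)\subset B'=B(f^L(x_1),R_1s)$. Let $\Delta$ be the tube over the ball $K$ times larger than $B'$. We fix constants $R_1\ll R_2\ll R_3$, independent of $s$ and $\gamma$. By Lemma~\ref{l.far}(2), $\Delta$ and the sets $f^j(B)$, $-1\le j<L$, are pairwise disjoint and avoid $P$.

\medskip\noindent\emph{Case 1. There are $i\in\{1,2\}$ and $j\ge1$ with $f^{-j}(x_i)\in B(x_1,R_3s)$ and $\alpha_j(x_i)\ge\lambda^{j/2}$.}

By Lemma~\ref{l.far}(2), $j\to\infty$ as $s\to0$, and $f^{-j}(x_i)$ is at distance at least $s$ from $P$. Hence $j\le n+C'\log(1/s)$, where $C'$ depends only on $P$. By \eqref{e.dom}, $f^{-j}$ contracts $\cW^{cu}(x_i)$ by a factor $\lambda^{j/3}$.

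Let $y_0$ be a point of the net close to $x_i$, and put $y_{m+1}=f^{-j}([x_i,y_m])$. Then
$$d(y_{m+1},x_i)\le\lambda^{j/4}d(y_m,x_i)+2R_3s,\qquad n^+(y_{m+1})\le n^+(y_m)+j+C.$$
For $m=\lceil4\log(1/s)/(j|\log\lambda|)\rceil$, the point $x=y_m$ has the required properties.

\medskip\noindent\emph{Case 2. There are no such $i,j$.} We contradict Lemma~\ref{l.block}(1).

\smallskip\noindent\emph{The future.}
Take a homoclinic orbit which meets $B'$, and let $q$ be its last point in $B'$. The later points of this orbit avoid $B$. Apply Theorem~\ref{t.connecting}, with its last sentence, to the segment from $x_1$ to $f^L(x_1)$ and to a long segment starting at $q$. We obtain $g_0$, equal to $f$ outside $\Delta$, for which $x_1\in W^s(P)$ and the forward orbit of $x_1$ never returns to $B$.

Let $\ee$ be a unit central vector at $x_1$. For $t=(t_1,t_2)\in[-1,1]^2$, let $T_t$ be supported in the two balls $B(x_i,s/3)$ and translate $B(x_i,s/6)$ by $100\eta t_is\,\ee$. Put $g_t=T_t\circ g_0$. It is $2\eps_0$-close to $f$. It equals $f$ outside $S=\Delta\cup f^{-1}(B)$, and its $C^0$ distance to $f$ is much smaller than $R_2s$. The forward orbit of $x_1$ does not depend on $t$. The leaf $W_t=W^{ss}_{g_t}(x_1)$ lies in $W^s(P)$ and has slope at most $\eta$ in $B$.

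\smallskip\noindent\emph{The pasts.}
Fix $i$. Let $B_j$ be the box centered at $f^{-j}(x_i)$ whose radius in each of the three directions is
$$r_j=10\eta s\,\lambda^{j/4}/\alpha_j(x_i).$$
A disk \emph{crosses} $B_j$ if it is a graph in $B_j$ over the whole $F$-ball and is tangent to the cone around $F$.

By \eqref{e.dom}, while the radii are small, $f$ maps $B_{j+1}$ across $B_j$ with room to spare. Up to $O(\gamma)$, the relative sizes are at most $\lambda^{1/4}$ along $E^s\oplus E^c$ and at least $\lambda^{-3/4}$ along $F$. We claim that $g_t$ also maps $B_{j+1}$ across $B_j$ for $j\ge1$, and that $g_0$ does so for $j=0$.

If $r_j\ge R_2s$, the room absorbs the perturbation. If $r_j<R_2s$, we show that $B_{j+1}$ misses $S$ (or $\Delta$, when $j=0$). Otherwise $f^{-J}(x_i)\in B(x_1,R_3s)$ for some $J\ge1$ with $j\le J\le j+L+N+1$. This $J$ is large by Lemma~\ref{l.far}(2). The inequality $r_j<R_2s$ gives $\alpha_J(x_i)\ge c\lambda^{J/4}\ge\lambda^{J/2}$, which puts us in Case 1. The claim follows.

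Next we find a disk of $W^u_{g_t}(P)$ crossing one of the boxes. Fix $\rho_1\ll\rho'/C_0$.
\begin{itemize}
\item Suppose that some $r_j$ exceeds $\rho_1$, and take the first such $j$. There is a finite set of homoclinic points, independent of $s$, one of whose plaques $\cW^{cu}$ crosses $B_j$ with room to spare. These plaques are compact parts of $W^u(P)$. Since $g_t\to f$ in the $C^0$ topology as $s\to0$, a disk of $W^u_{g_t}(P)$ crosses $B_j$.
\item Otherwise, note that $r_j\to0$, because $x_i\in W^u(P)$ and the central exponent of $P$ exceeds $-\chi_0$. For large $j$ the box $B_j$ lies in the neighborhood of $P$ where $g_t=f$, and $W^u_{loc}(P)$ crosses it.
\end{itemize}
Iterating forward, we obtain disks $\Sigma_i(t)\subset W^u_{g_t}(P)$ which depend continuously on $t$. The disk $\Sigma_i(t)$ crosses the translate of $B_0$ by $100\eta t_is\,\ee$.

\smallskip\noindent\emph{The intersection.}
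Near $x_i$, the central and $F$-coordinates of $W_t$ are within $3\eta s$ of those of $x_i$. The projections of $W_t$ and $\Sigma_i(t)$ along $E^c$ therefore meet at exactly one point. The signed central distance between the two manifolds over this point is continuous in $t$, and has the sign of $t_i$ when $t_i=\pm1$. By the Poincar\'e--Miranda theorem, for some $t$ the leaf $W_t$ meets $\Sigma_1(t)$ at a point $a$ and $\Sigma_2(t)$ at a point $b$.

The point $a$ is homoclinic to $P$ for $g_t$, and $b\in W^u(P)\cap W^{ss}(a)$. The forward orbits of $a$ and $b$ follow that of $x_1$, so they never return to $B(x_1,2s)$. Thus $b\notin P\cup\Orb(a)$, contradicting Lemma~\ref{l.block}(1).
\end{proof}

\section{Perturbing in the gaps: proof of Theorem~\ref{t.homoclinic}}\label{s.gaps}

\subsection{Tight pairs and their gaps}

Let $\theta>0$ be a small constant. For a steep pair with $v=y-a$, put
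$$\varphi(a,y)=|v^s|\exp\Big(\frac{|v^c|+|v^u|}{\theta|v^s|}\Big).$$
This function is symmetric and comparable to the scale $s$. Moving one of the points by $r\ll s$ changes $\log\varphi$ by at most $Cr/s$.

By \eqref{e.dom} there are $C_*>1$ and $c_*>0$, depending only on $\lambda$ and $C_0$, such that:
\begin{itemize}
\item if the slope exceeds $C_*\theta$, one backward iterate lowers $\log\varphi$ by at least $c_*$;
\item if the slope is less than $\theta/C_*$, one forward iterate lowers $\log\varphi$ by at least $c_*$.
\end{itemize}
We fix $\theta=10^{-4}/C_*$.

A steep pair $(a,y)$ is \emph{tight} if $a$ is homoclinic, $y$ minimizes $\varphi(a,\cdot)$, and the slope lies in $[\theta/C_*,C_*\theta]$. Any steep pair of small scale with $a$ homoclinic can be \emph{tightened}, by alternately minimizing in $y$ and iterating. Each iterate lowers $\log\varphi$ by at least $c_*$ and raises $n^-(a)$ by at most $1$. The process stops by Lemma~\ref{l.far}(1).

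Let $(a,y)$ be tight. Then $|v^u|=O(\gamma)s$, since otherwise $\varphi(a,[y,a])<\varphi(a,y)$. So $|v^c|$ is comparable to $\theta s$. Write $y_{-i}=f^{-i}(y)$. Orient $E^c_y$ from $y$ towards $a$, and transport this orientation to the points $y_{-i}$. For a suitable constant $C_2$ independent of $\gamma$, put
$$\ell_0=1.85|v^c|,\qquad \ell_{i+1}=\min\big(\rho'/200,\ e^{-C_2\gamma}\ell_i/\alpha(y_{-i-1})\big).$$

\begin{lemm}\label{l.gap}
No point of $H$ has the form $y_{-i}+w$ with $0<w^c\le\ell_i$ and $|w^s|+|w^u|\le50w^c$.
\end{lemm}

\begin{proof}
Let $q$ be such a point, and consider $f^i([q,y_{-i}])\in H\cap\cW^{cs}(y)$. By \eqref{e.dom} and the definition of $\ell_i$, it has the form $y+w$ with
$$0<w^c\le1.9|v^c|,\qquad |w^s|\le60w^c,\qquad |w^u|=O(\gamma)w^c.$$
Replacing $y$ by this point lowers $|v^c|$ by at least $w^c/20$ and changes $v^s$ by at most $61w^c$. So $\log\varphi$ changes by at most $\frac{w^c}{|v^s|}\big(200C_*-\frac1{30\theta}\big)<0$. This contradicts tightness.
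\end{proof}

We now fix $\eps>0$, small with respect to all the constants chosen so far that are independent of $\gamma$. We require in particular that $P$, and the finitely many periodic orbits in $H$ of period at most $N$, have central exponent less than $-20\eps$. The parameter $\gamma$ is chosen after $\eps$.

For a tight pair $(a,y)$ of scale $s$, put $n=n^-(a)$. Let $k$ be the least positive integer such that
\begin{equation}\label{e.k}
\alpha_k(y)\le se^{-\eps k/2}.
\end{equation}
If there is none, $k$ denotes an arbitrarily large integer. In both cases $\log(1/s)\le k\log C_0$.

Consider the homoclinic points $x\in\cW^{cu}(a)$ such that
\begin{equation}\label{e.radius}
d(x,a)\le4C_1s\Big(1+\frac1{1+n^+(x)}\Big).
\end{equation}
The point $a$ is one of them. Let $a'$ be one for which $n^+$ is least, and put $D=P\cup\Orb(a')$.

\begin{lemm}\label{l.future}
Let $T=\max(n,k)$. Then $n^+(a')\le C_3T$, with $C_3$ independent of $\gamma$. Moreover $\log(1/s)/T\to0$ as $s\to0$.
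\end{lemm}

\begin{proof}
This is clear if $k$ is arbitrarily large. Otherwise restart $y$ at time $-k$. By \eqref{e.restart}, we obtain $y'$ with $n^-(y')\le k+C$ and $d(y,y')\le se^{-\eps k/3}$. Lemma~\ref{l.short} for the pair $(a,y')$ gives a point $x$, and $[a,x]$ satisfies \eqref{e.radius}. This proves the first assertion. The second is Lemma~\ref{l.long} for the steep pair $(a',[y,a'])$.
\end{proof}

\subsection{Pushing a strong stable leaf towards the edge of the gap}

\begin{lemm}\label{l.push}
Fix $c_0>0$. Let $s$ be small and $i<k$ be large. If $y_{-i}$ is at distance at least $c_0$ from the periodic points of $H$ of period at most $N$, then $d(y_{-i},D)\le Ce^{-\eps i/2}$.
\end{lemm}

\begin{proof}
The vector $a'-y$ has central component $(1+O(\gamma))|v^c|$ and $F$-component at most $9C_1s$. So there is $i_1$, independent of $\eps$, such that after $i_1$ backward iterates the $F$-component is less than $1/200$ of the central one. Put $i_0=i_1+\lceil2/\eps\rceil$.

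\smallskip\noindent\emph{The perturbation.}
Let $Y=\{y_{-j}:0\le j\le i_0\}$ and
$$\delta(z)=\min\big(d(z,H),\tfrac12d(z,Y)\big).$$
For $z$ near $H$, let $\ee$ be a unit central vector at $z$ and $z^\pm=z\pm\frac1{10}\delta(z)\ee$. Put
$$V(z)=200\,\eps\,\big(\delta(z^+)-\delta(z^-)\big)\,\ee.$$
This does not depend on the sign of $\ee$. We cut $V$ off at distance $\rho$ from $H$. Then $|V|\le40\eps\delta$, and the Lipschitz constant of $V$ is at most a fixed multiple of $\eps$.

Replace $V$ by a smooth field which vanishes near $H$ and has a comparable Lipschitz constant. We take it so $C^0$-close to $V$ that the finitely many estimates below are unaffected. Define $g$ by $g^{-1}(z)=f^{-1}(z-V(z))$. Then $g\in\cU_1$, and $g=f$ near $H$.

\smallskip\noindent\emph{The size of the push.}
Let $z=y_{-j}+w$ with $w^s=0$, $w^c=h>0$ and $|w^u|\le h/100$. Assume that $h\le\ell_j/1.8$ if $j\le i_0$, and that $h\le\ell_j/10$ if $j>i_0$. We claim that
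\begin{equation}\label{e.push}
2\eps h\le V(z)^c\le50\eps h.
\end{equation}

The upper bound follows from $\delta(z)\le1.01h$. By Lemma~\ref{l.gap}, a point of $H$ within $3h$ of $z$ is of one of two types. It is \emph{behind} if its central coordinate relative to $y_{-j}$ is less than $h/8$. It is \emph{ahead} if this coordinate exceeds $\ell_j$. In particular $\delta(z)\ge0.39h$.

A point $q$ realizing $\delta(z^+)$ lies within $2.4h$ of $z$, and we show that it is behind. If $j>i_0$, no point ahead is that close. If $j\le i_0$, the point $y_{-j}\in Y$ gives $\delta(z^+)\le0.54h$. The points ahead are at distance more than $0.7h$ from $z^+$, and they are not in $Y$ by Lemma~\ref{l.far}(2). So $q$ is behind in both cases.

With $\tau=\delta(z)/10$, we get $d(z^+,q)^2-d(z^-,q)^2\ge3.4\tau h$. Both distances are at most $2.5h$, so $\delta(z^+)-\delta(z^-)\ge\tau/3\ge h/100$. This proves \eqref{e.push}.

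\smallskip\noindent\emph{The backward orbit.}
For $i_1\le j\le i$ we construct points $z_j\in W^{ss}_g(f^{-j}a')$ of the above form, with heights $h_j$.

The leaf $W^{ss}_g(f^{-i_1}a')$ has slope $O(\eps)$, and $\eps$ was chosen after $i_1$ and $\theta$. So it contains a suitable point $z_{i_1}$, with $h_{i_1}/\ell_{i_1}$ close to $1/1.85$.

Given $z_j$, the vector $g^{-1}(z_j)-y_{-j-1}$ has $E^s$-component $O(\gamma)h_j$. We cancel this component by sliding along the local strong stable manifold of $g$, and call the result $z_{j+1}$. These manifolds exist because the slides are contracted under forward iteration, so that the forward orbits stay near $H$. By \eqref{e.dom} and \eqref{e.push}, the bound on $w^u$ is preserved and
$$0<h_{j+1}\le e^{-3\eps/2}h_j/\alpha(y_{-j-1}).$$
Since \eqref{e.k} fails for $j<k$, we get
$$h_j\le Cse^{-\eps j}/\alpha_j(y)\le Ce^{-\eps j/2}.$$
We also have $h_j\le CsC_0^j$, so all the heights tend to $0$ with $s$. At each step, either $h_j/\ell_j$ is multiplied by at most $e^{-\eps}$, or $\ell_{j+1}=\rho'/200$ and the ratio is tiny. So the hypotheses of \eqref{e.push} persist.

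Finally, apply Lemma~\ref{l.block}(2) to $g$, $y_{-i}$ and $z_i$.
\end{proof}

\subsection{An orbit close to the edge can be shortened}

\begin{prop}\label{p.stretch}
Let $(a,y)$ be tight and of small scale, and assume that $k\ge n/2$. Then some subsegment of $f^{-n}(a),\dots,a$ has central product at most $e^{-\eps k/8}$.
\end{prop}

\begin{proof}
By Lemma~\ref{l.future}, $s\ge e^{-\gamma k}$ and $n^+(a')\le2C_3k$.

\smallskip\noindent\emph{Choice of a time.}
We argue as in Pliss' lemma. For $j<k$, \eqref{e.subexp} and the failure of \eqref{e.k} give $-\eps k\le\log\alpha_j(y)\le O(\gamma)k$. Let $i$ maximize $\log\alpha_j(y)+4\eps j$ over $0\le j<k$. Then $i\ge k/2$, and
\begin{equation}\label{e.pliss}
\text{the central product of }y_{-i},\dots,y_{-i+m-1}\text{ is at least }e^{-4\eps m}\quad(1\le m\le i).
\end{equation}
By the choice of $\eps$, this keeps $y_{-i}$ at a distance independent of $s$ from $P$ and from the periodic points of period at most $N$. So Lemma~\ref{l.push} gives a point $b=f^t(a')$ such that
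$$d(b,y_{-i})\le e^{-\eps k/5}.$$

\smallskip\noindent\emph{The time $t$ is negative.}
Suppose that $t\ge0$, and let $m=4\lfloor\eps k/(40\log C_0)\rfloor$. The first $m$ iterates of $b$ stay within $e^{-\eps k/10}$ of those of $y_{-i}$. They therefore satisfy \eqref{e.pliss} with $5\eps$ in place of $4\eps$.

If $n^+(a')\le t+m/2$, the second half of this segment lies in $W^s_{loc}(P)$. By \eqref{e.subexp}, the whole segment then has central product less than $e^{-9\eps m}$, which is impossible. Hence $n^+(a')>t+m/2$, and in particular $t\le2C_3k$.

Let $t'=t+m/4$. Choose $q$ in the net close to $f^{t'}(a')$, and put $x=f^{-t'}([f^{t'}(a'),q])$. We use \eqref{e.dom} for the first $m/4$ backward iterates and \eqref{e.subexp} for the other $t$. This gives
$$d(x,a')\le(\lambda e^{6\eps})^{m/4}\,Ce^{O(\gamma)k}\le\lambda^{m/10}.$$
The point $[a,x]$ is within $2d(x,a')$ of $a'$, and $n^+([a,x])\le t'+C<n^+(a')$. Lowering $n^+$ enlarges the radius in \eqref{e.radius} by at least $cs/k^2\ge e^{-2\gamma k}$. This exceeds $2\lambda^{m/10}$. So $[a,x]$ satisfies \eqref{e.radius}, contrary to the choice of $a'$.

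\smallskip\noindent\emph{The past of $b$ is strongly contracted.}
By \eqref{e.subexp}, $\ell_i\ge e^{-O(\gamma)k}$. Let $r=e^{-C_4\gamma k}$, where $C_4$ is large and independent of $\gamma$. Since $b$ is not close to $P$, we have $t\ge-n-C$. So there is an integer $J=n+t+O(\gamma)k\le3k$ such that $f^{-J}(b)$ is within $r^2$ of a point $p\in P$.

Let $q$ be given by Lemma~\ref{l.twosided} for $p$ and $r$, and put $q'=f^J([q,f^{-J}b])\in H$. We choose the side of $q$ so that $q'-b$ is positive for the orientation at $y_{-i}$. This vector is almost central, of length $r\,\alpha_J(b)\,e^{O(\gamma)k}$. For $C_4$ large, this length is less than $\ell_i/2$ by \eqref{e.subexp}.

By Lemma~\ref{l.gap}, the length must then be at most $10\,d(b,y_{-i})$. Hence $\alpha_J(b)\le e^{-\eps k/6}$. Only $O(\gamma)k$ points of this segment precede $f^{-n}(a')$. Moreover the backward orbits of $a$ and $a'$ stay $\rho$-close. The proposition follows.
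\end{proof}

\subsection{End of the proof}

For a tight pair of small scale, Proposition~\ref{p.stretch} gives $k\le Cn$. In particular \eqref{e.k} does have a solution. By Lemma~\ref{l.future}, $n/\log(1/s)\to\infty$ as $s\to0$.

Tightening raises $n^-$ by at most $1/c_*$ times the decrease of $\log\varphi$. So the same conclusion holds for all steep pairs with a homoclinic first point. On the set of these pairs, for each $\kappa>0$, the function
$$\Phi(a,y)=\log\varphi(a,y)+\kappa\,n^-(a)-\frac1{1+n^-(a)}$$
is therefore bounded below. Since $H$ has a strong connection and homoclinic points are dense, $\inf\Phi\to-\infty$ as $\kappa\to0$.

Take $\kappa$ small and a pair with $\Phi<\inf\Phi+\kappa/2$. Its scale is small, and $n$ and $k$ are large. Tightening does not increase $\Phi$, so we may assume that the pair is tight. We construct a pair with $\Phi$ smaller by at least $\kappa$, which is a contradiction.

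\smallskip\noindent\emph{If $k<n/2$.}
Replace $y$ by an extremely close homoclinic point, and restart it at time $-k$. We obtain a homoclinic point $y'$ with $n^-(y')\le k+C\le2n/3$ and $d(y,y')\le se^{-\eps k/3}$. Pass to the pair $(y',a)$. The term $\log\varphi$ increases by at most $Ce^{-\eps k/3}$. The last term of $\Phi$ decreases by at least $c/k$, and the middle one by at least $\kappa$.

\smallskip\noindent\emph{If $k\ge n/2$.}
Let $[t_1,t_2]\subset[-n,0]$ be the time interval given by Proposition~\ref{p.stretch}. Let $t_3$ be the largest time such that the central product over $[t_3,t_2]$ is at most $e^{-\eps k/16}$. Then $t_3-t_1\ge ck$.

Restart $a$ at time $t_3$. By \eqref{e.subexp}, \eqref{e.restart} and the bound $s\ge e^{-\gamma k}$, we obtain a homoclinic point $a''$ with $n^-(a'')<n$ and $d(a,a'')\le se^{-\eps k/20}$. Pass to the pair $(a'',y)$. The term $\log\varphi$ increases by at most $Ce^{-\eps k/20}$. The last term of $\Phi$ decreases by at least $(2k+1)^{-2}$, and the middle one by at least $\kappa$.

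\smallskip
This proves Theorem~\ref{t.homoclinic}.\qed

\section{There are no aperiodic classes: proof of Theorem~\ref{t.aperiodic}}\label{s.aperiodic}

Assume that $\La$ is an aperiodic class, and take $F=E^u$. We will join the strong manifolds of a nearby periodic orbit, contradicting Lemma~\ref{l.cycle}.

All central exponents vanish, so $\log\alpha$ is cohomologous to a function smaller than $\gamma$. After multiplying the metric by a positive function, we may assume that $|\log\alpha|\le\gamma$ near $\La$. This changes neither angles nor the $C^1$ size of perturbations at small scales. The bounds $\lambda$ and $C_0$ can still be taken independent of $\gamma$.

We use parameters $\eps\ll\eps_0$, $\eta=\eps^4$ and $\gamma\ll\eta^2$. In this section $C$ and $c$ are independent of these parameters.

\subsection{A periodic orbit close to the class}

\begin{lemm}\label{l.pairs}
$\La$ contains pairs of arbitrarily close points with $|v^u|\ge2|v^s+v^c|$. It also contains such pairs with $|v^s|\ge2|v^c+v^u|$.
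\end{lemm}

\begin{proof}
By symmetry it is enough to prove the first assertion. Take trapped plaques $\cW^{cs}$ of arbitrarily small diameter $r$, a point $x\in\La$, and a return $y=f^m(x)$ very close to $x$. Let $z=\cW^{cs}(x)\cap W^{uu}_{loc}(y)$. The forward orbit of $z$ stays $r$-close to that of $x$. If $z\ne y$, iterate until the images of $y$ and $z$ are at least $10r$ apart. The images of $x$ and $y$ then form the required pair.

Suppose that $z=y$. By trapping and continuity, each point of $f^m(\overline{\cW^{cs}(x)})$ is joined to $\cW^{cs}(x)$ by a short segment in the unstable cone. The forward orbits of both ends stay $2r$-close to that of $x$, so the segment is trivial. Hence $f^m$ maps $\overline{\cW^{cs}(x)}$ into $\cW^{cs}(x)$.

Let $\omega\subset\cW^{cs}(x)$ be the $\omega$-limit set of $x$ for $f^m$. All its backward iterates have diameter at most $r$, so it contains no steep pair. It is thus totally ordered by the central coordinate, and $f^m$ acts on it monotonically. Its largest point is periodic, a contradiction.
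\end{proof}

There are periodic orbits in any neighborhood of $\La$. Indeed, thicken thin trapped plaques $\cW^{cs}$ slightly in the unstable direction. Along a close return $x,\dots,f^m(x)$, each of the resulting boxes is mapped across the next. The usual fixed point argument gives a periodic orbit through them.

Suppose that $E^c$ has no invariant orientation over $\La$. Then the dynamics on the orientation cover is minimal, so we may choose a return which reverses the orientation. The periodic orbit then has a negative central multiplier.

Fix such an orbit $Q$, with a negative multiplier if $E^c$ has no invariant orientation. By minimality, it is as close to $\La$ in the Hausdorff distance as we wish.

Two nearby points of $Q$ form an \emph{$s$-pair} if $|v^s|\ge\eta|v^c+v^u|$, and a \emph{$u$-pair} if $|v^u|\ge\eta|v^s+v^c|$. By Lemma~\ref{l.pairs}, $Q$ has pairs of both kinds, as short as we wish.

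\subsection{Gluing pseudo-orbits outside $Q$}

Put $\delta(z)=d(z,Q)$. The \emph{relative distance} between $z,z'\notin Q$ is $d(z,z')/\min(\delta(z),\delta(z'))$. A \emph{$\zeta$-chain} is a sequence near $Q$ in which the image of each term is at relative distance at most $\zeta$ from the next term. It is \emph{sparse} if any two of its terms are at relative distance at least $1/2$.

\begin{lemm}\label{l.glue}
There is $\zeta>0$, independent of $\eps$, $\gamma$ and $Q$, for which the following configuration is impossible:
\begin{itemize}
\item $Z_1,\dots,Z_m$ are sparse $\zeta$-chains, with $2\le m\le4$;
\item $Z_1$ is a backward orbit in $W^{uu}(Q)$, $Z_m$ is a forward orbit in $W^{ss}(Q)$, and the other chains are finite;
\item the last term of each chain is at relative distance at most $\zeta$ from the first term of the next.
\end{itemize}
\end{lemm}

\begin{proof}
Let $A$ be large compared with $1/\eps_0$, and take $\zeta=A^{-20}$. A \emph{system} is obtained by keeping, in order, an initial part of $Z_1$, subintervals of some of the middle chains, and a final part of $Z_m$. Its \emph{gap} is the largest relative distance at a junction between consecutive pieces.

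Let $m(t)\in\{2,3,4\}$ be the least number of pieces of a system with gap at most $t$. For some $t\in\{\zeta,A^3\zeta,A^6\zeta\}$ one has $m(t)=m(A^3t)$. Among the systems with $m(t)$ pieces and gap at most $At$, choose one from which as many terms as possible have been removed. This is possible because $Z_1$ and $Z_m$ approach $Q$ in orthogonal directions. By these choices:
\begin{itemize}
\item terms of non-consecutive pieces are at relative distance more than $A^3t$, so that no piece consists of a single term;
\item terms of consecutive pieces, other than the two at their junction, are at relative distance more than $At$.
\end{itemize}

Delete the last term of each piece except the final one. We obtain a pseudo-orbit with finitely many jumps. The jumps have relative size at most $3At$ at the junctions and at most $t$ elsewhere. Take balls of relative radius $A^2t$ at the junctions and $At/10$ at the other jumps. By the two properties above and sparseness, these balls are pairwise disjoint and each contains only one term.

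Each jump is realized by a perturbation of $C^1$ size $O(1/A)$ in its ball. The resulting diffeomorphism equals $f$ near $Q$ and contradicts Lemma~\ref{l.cycle}.
\end{proof}

\subsection{Descending to $Q$ along the central direction}

Let $(a,b)$ be a shortest $s$-pair. Put $v=b-a$ and $d=|v|$. We record two consequences of minimality.

\begin{itemize}
\item[(A)] \emph{If two points of $Q$ differ by a vector $w$ with $|w|\le(1-\eta)d$, then $|w^s|\le\eta^2|w|$.}

Otherwise some backward iterate, of order $O(\log(1/\eta))$, is an $s$-pair. The first such iterate has length at most $(1+C\eta^2+O(\gamma))|w|<d$.

\item[(B)] \emph{If $q\in Q$, $z\in W^{ss}_{loc}(q)$ and $d(z,q)\le2d$, then $\delta(z)\ge c\,d(z,q)$.}

After a bounded number of forward iterates we may assume that $d(z,q)\le d/2$. A point of $Q$ within $d(z,q)/2$ of $z$ would then form with $q$ an $s$-pair shorter than $d$.
\end{itemize}

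We also use the following remark. Suppose that along a chain $\delta$ is comparable to a geometrically monotone sequence, with constants depending only on $\eps$. Then the chain is sparse, provided it is close enough to $\La$. Indeed, two relatively close terms would have a bounded difference of indices, and $\La$ has no periodic point. By (B), this applies to the forward orbit of any point $z\ne q$ as in (B).

Iterate $(a,b)$ backward, if necessary, until the $E^s$-component first lies in $[d/C_0,d]$. Call the resulting pair $(q_0,b_0)$. Let $z_0\in W^{ss}_{loc}(b_0)$ be the point such that $v_0=z_0-q_0$ lies in $E^c\oplus E^u$. Then
$$cd\le\delta(z_0)\le|v_0|\le(1+O(\gamma))d,\qquad v_0^c=v^c+O(\gamma)d.$$

\begin{lemm}\label{l.descent}
There is a sparse $C\eps$-chain $(\dots,z_2,z_1,z_0)$ such that, for large $i$, $z_i=q_i+v_i$ with
$$q_i\in Q,\qquad f(q_{i+1})=q_i,\qquad v_i\in E^c,\qquad |v_{i+1}|=e^{-\eps^3+O(\gamma)}|v_i|,$$
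and $Df$ maps the orientation of $v_{i+1}$ to that of $v_i$.

Assume moreover that no $u$-pair is shorter than $d$, that $|v^c|\ge\eps d$, and that $E^c$ has an invariant orientation. Then $v_i$ has the sign of $v^c$ for large $i$.
\end{lemm}

\begin{proof}
We construct $q_i\in Q$ and $v_i\in E^c\oplus E^u$ inductively, so that $z_i=q_i+v_i$ satisfies $\delta(z_i)\ge\eps|v_i|/10$.

Put $q=f^{-1}(q_i)$. Let $w$ be the image of $v_i$ under the block diagonal part of $Df^{-1}$, multiplied by $1-\eps$ if $i=0$ and by $e^{-\eps^3}$ otherwise. Here and below we discard the $E^u$-component of a vector whenever it is less than $\eta$ times its length. We also keep the central component non-zero, by a negligible change if needed.
\begin{itemize}
\item If $\delta(q+w)\ge\eps|w|/10$, put $q_{i+1}=q$ and $v_{i+1}=w$.
\item Otherwise we \emph{switch}. Let $q_{i+1}$ be the point of $Q$ nearest to $q+w$, and let $v_{i+1}$ be the component of $(q+w)-q_{i+1}$ along $E^c\oplus E^u$.
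\end{itemize}

The first step is a jump of relative size at most $C\eps$. It is not a switch, and it gives $|v_1|\le(1-0.9\eps)d$. At later steps, $|w|\le e^{-\eps^3/2}|v_i|$ and $\delta(q+w)\ge c\eps|v_i|$. At a switch, (A) applies to $(q,q_{i+1})$, so the omitted $E^s$-component is at most $C\eta^2|w|$. Hence the later jumps have relative size at most $C\eps^2$, the inductive inequality persists, and $|v_i|$ decreases geometrically.

The chain is sparse by the remark above. Switches stop once $|v_i|$ is much smaller than the distances between points of $Q$. After that the $E^u$-component is eventually discarded. This proves the first assertion.

Under the additional hypotheses, (A) also holds for the $E^u$-component. So at each switch the vector $q_{i+1}-q$ makes an angle at most $C\eta^2$ with $E^c$. We show that switches preserve the sign of the central component.

First, there is no switch during the $O(\log(1/\eps))$ steps needed to discard the $E^u$-component. Otherwise iterate $(q,q_{i+1})$ forward to the time of $(a,b)$. It stays almost central, and we obtain $q'\in Q$ with
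$$q'-a=(1+O(\eps))v^c+O(\eta^2)d.$$
Since $|v^c|\ge\eps d$, this gives $|b-q'|^2\le d^2-\frac12|v^c|^2\le(1-\eta)^2d^2$. By (A), $|v^s|\le C\eta^2d$. This is impossible for an $s$-pair.

At a later switch, let $\sigma$ be the ratio of the central components of $q_{i+1}-q$ and $w$. Then $|\sigma-1|<\eps/10+O(\eta)$. One step earlier, the corresponding ratio for $f(q_{i+1})$ was $\sigma e^{-\eps^3+O(\eta)}$. By the inductive inequality, it differed from $1$ by at least $\eps/10-O(\eta)$. Since $\eta\ll\eps^3\ll\eps$, this forces $\sigma<1$. So $v_{i+1}$ has the sign of $w$.
\end{proof}

\subsection{End of the proof}

Replacing $f$ by $f^{-1}$ if necessary, we may assume that no $u$-pair is shorter than $d$. Then (B) also holds for the strong unstable manifolds. Choose $\eps$ much smaller than the constant $\zeta$ of Lemma~\ref{l.glue}.

\smallskip\noindent\emph{If $|v^c|<\eps d$.}
This is similar to the twisted position of \cite{BGW,C2}. The point $z\in W^{uu}_{loc}(q_0)$ with $E^u$-component $v_0^u$ is at relative distance at most $C\eps$ from $z_0$. The backward orbit of $z$ and the forward orbit of $z_0$ are sparse. They contradict Lemma~\ref{l.glue}.

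\smallskip\noindent\emph{If $|v^c|\ge\eps d$.}
Apply the first part of Lemma~\ref{l.descent} to $f^{-1}$ and a shortest $u$-pair. This gives a sparse chain $(z'_0,z'_1,\dots)$, where $z'_0\in W^{uu}(Q)$ has a sparse backward orbit. For large $j$ it has the form $z'_j=q'_j+v'_j$ with $v'_j\in E^c$.

Apply the lemma to $f$ as well, obtaining $(\dots,z_1,z_0)$. We can arrange that the two chains approach $Q$ on the same side. If $E^c$ has an invariant orientation, we use the second part of the lemma, with $(a,b)$ or $(b,a)$. Otherwise the multiplier of $Q$ is negative, and both chains visit both sides.

Call a pair $(i,j)$ of large indices \emph{matched} if $q_i=q'_j$ and $v_i,v'_j$ have the same sign. If $(i,j)$ is matched, so is $(i+1,j-1)$, and this change lowers $\log(|v_i|/|v'_j|)$ by $2\eps^3+O(\gamma)$. Start from a matched pair with $i$ fixed and $j$ very large. The logarithm is positive at first, and it becomes negative before $j$ leaves the range of large indices. So for some matched pair, $z_i$ and $z'_j$ are at relative distance at most $C\eps^3$.

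The backward orbit of $z'_0$, the chains $(z'_0,\dots,z'_j)$ and $(z_i,\dots,z_0)$, and the forward orbit of $z_0$ now contradict Lemma~\ref{l.glue}. This proves Theorem~\ref{t.aperiodic} and completes the proof of Theorem~\ref{t.main}.\qed

\end{document}
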